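\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[The Maximum Number of Equilateral Triangles]{On the Maximum Number of Equilateral Triangles in a Finite Planar Set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The maximum number of equilateral triangles with vertices in an $n$-point subset of the plane is shown to be
\[
\Big(\frac13-\frac{\sqrt3}{4\pi}\Big)n^2-\frac n3+\Phi_n n^{3/4}+O(n^{2/3}),
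\]
where $\Phi_n$ is explicit and oscillates between two positive constants.
Equivalently, the maximum is $n(n-1)/3-M(n)+O(n^{2/3})$, where $M(n)$ is the least second moment of $n$ points of the unit triangular lattice.
For large $n$, every optimal set is shown to be similar to a subset of that lattice which agrees with a disk outside an annulus of width $O(n^{-1/6})$.
\end{abstract}
\maketitle

\section{Introduction}

A question of Erd\H os and Purdy \cite{EP} asks how many equilateral triangles can have their vertices among $n$ points of the plane; see \cite{BMP} for its history and its many relatives.
For a finite subset $V$ of the plane, let $S(V)$ be the number of such triangles, and let $S(n)$ be the maximum of $S(V)$ over all $n$-sets.
An $n$-set with $S(V)=S(n)$ is called {\it optimal}.

\'Abrego and Fern\'andez-Merchant \cite{AF} proved that the maximum is attained by a subset of the triangular lattice, and that
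\[
\gamma n^2+O(n^{3/2})\le S(n)\le\frac{(n-1)^2}{4},\qquad\text{where }\gamma=\frac13-\frac{\sqrt3}{4\pi}=0.1955\ldots.
\]
Their lower bound comes from lattice disks, and they conjectured that $S(n)/n^2\to\gamma$.
The best published upper bound known to us is due to \'Abrego, Fern\'andez-Merchant, Katz, and Kolesnikov \cite[Theorem 1.1]{AFKK}:
\begin{equation}\label{old}
S(n)\le\lfloor(4n-1)(n-1)/18\rfloor .
\end{equation}

We determine the first three terms in the asymptotic expansion of $S(n)$.
Identify the plane with $\C$, with inner product $\ip xy=\operatorname{Re}(x\bar y)$, and put $\omega=e^{2\pi i/3}$.
The unit triangular lattice $\Lambda=\Z[\omega]$ has density $\rho=2/\sqrt3$ and dual lattice $\Lambda^*=i\rho\Lambda$.
Define $R_n>0$ by $\rho\pi R_n^2=n$, and set
\[
F(r,c)=\frac{\rho^{1/4}}{\pi^{11/4}}\sum_{\xi\in\Lambda^*\smallsetminus\{0\}}\frac{\cos(2\pi r|\xi|-5\pi/4)\,\cos(2\pi\ip\xi c)}{|\xi|^{5/2}},
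\qquad
\Phi_n=\max_{c\in\C}F(R_n,c).
\]
The series converges absolutely and uniformly.
The {\it second moment} $M(V)$ of a finite set is the sum of the squared distances from its points to its centroid.
Let $M(n)$ be the least second moment of an $n$-subset of $\Lambda$, a quantity that occurs in the penny-packing problem of Graham and Sloane \cite{GSl}.

\begin{theorem}\label{main}
We have
\begin{align*}
S(n)&=\gamma n^2-\frac n3+\Phi_n n^{3/4}+O(n^{2/3})\\
&=\frac{n(n-1)}3-M(n)+O(n^{2/3}).
\end{align*}
Moreover, $0<\liminf\Phi_n<\limsup\Phi_n<\infty$.
\end{theorem}

Thus $S(n)-\gamma n^2+n/3$ has order exactly $n^{3/4}$, and its ratio to $n^{3/4}$ has no limit.
The leading term is the one conjectured in \cite{AF}, and $S(n)<\gamma n^2$ for all large $n$.

Theorem \ref{main} comes from a description of the optimal sets.
We say that $V\subseteq\Lambda$ is {\it $(c,R,w)$-round} if $|x-c|\le R+w$ for all $x\in V$ and $|x-c|\ge R-w$ for all $x\in\Lambda\smallsetminus V$.

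\begin{theorem}\label{structure}
There is a constant $C$ such that, for all large $n$, every optimal $n$-set is similar to a $(c,R_n,Cn^{-1/6})$-round subset of $\Lambda$, for some $c$ with $F(R_n,c)\ge\Phi_n-Cn^{-1/12}$.
\end{theorem}

We do not find $S(n)$ exactly.
The error term $O(n^{2/3})$ comes from the classical estimate in the circle problem, and we do not claim that it is best possible.
Our proofs use compactness and give no explicit constants, so they do not replace \eqref{old} for any particular $n$.

Section \ref{disks} uses Pick's theorem to count the triangles in a disk centered at a lattice point, and Sections \ref{sectors}--\ref{round} extend the count to round sets.
Sections \ref{continuous}--\ref{nearly} show that a nearly optimal set is within $o(n)$ points of a lattice disk.
Section \ref{optimal} shows that an optimal set is round and proves both theorems.

Several methods are borrowed.
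The decomposition into sets of small doubling follows Green and Sisask \cite{GS}, and the limit group is that of Szegedy \cite{Sz}.
Passing to a continuous model and rearranging there is the strategy of Krachun and Petrov \cite{KP} for sums of dilates, and of Ran{\dj}elovi\'c, Shao, Xu, Zhang, and Zhou \cite{RSXZZ} for linear equations over $\Z$.
The boundary analysis in Section \ref{optimal} is a discrete counterpart of Christ's perturbative analysis of the Riesz--Sobolev inequality \cite{Ch}.

\section{Triangles in Lattice Disks}\label{disks}

The nonconstant solutions of
\begin{equation}\label{eq}
x+\omega y+\omega^2z=0
\end{equation}
are the equilateral triangles, each listed in three cyclic orders.
Any two entries of a solution determine the third, and if two lie in $\Lambda$, so does the third.
For a finite set $V$ and $x\in\C$, let $\deg_V(x)$ be the number of $(y,z)\in V^2$ satisfying \eqref{eq}.
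This is the number of equilateral triangles that $x$ forms with two points of $V$, plus one if $x\in V$.
The number of solutions of \eqref{eq} in $V^3$ is
\[
T(V)=\sum_{x\in V}\deg_V(x)=3S(V)+|V|.
\]
We write $D(c,r)$ for a closed disk and $\Lambda(c,r)=\Lambda\cap D(c,r)$.

\begin{lemma}\label{pick}
If $V=\Lambda(0,r)$ has $n$ points, then
\[
S(V)=\frac{n(n-1)}3-\sum_{x\in V}|x|^2 .
\]
If $x\in\Lambda$ and $|x|=r>0$, then $\deg_V(x)=(2n+1)/3-|x|^2$.
\end{lemma}

\begin{proof}
Let each triangle share one unit of weight equally among those of its vertices that are farthest from $0$.
Fix $x\in V\smallsetminus\{0\}$.
A solution of \eqref{eq} has $|y|,|z|\le|x|$ exactly when $y$ lies in the lens $D(0,|x|)\cap D(x+\omega x,|x|)$, whose corners are $x$ and $\omega x$.
The weight given to $x$ is $1$ if $y$ is interior to the lens, $1/2$ if $y$ is on one of the two open arcs, $1/3$ if $y=\omega x$, and $0$ if $y=x$.

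The chord from $x$ to $\omega x$ cuts the lens into two segments, which are exchanged by the lattice symmetry $y\mapsto x+\omega x-y$.
Let $\sigma$ count the lattice points of one segment, with weight $0$ at the corners and $1/2$ on the rest of the boundary.
Then $x$ receives $2\sigma+1/3$.

Let $\nu(x)$ count the lattice points of $D(0,|x|)$, with weight $1/2$ on the boundary.
This disk consists of three rotated copies of the segment and the triangle with vertices $x,\omega x,\omega^2x$, whose area is that of $\frac32|x|^2$ fundamental cells.
Pick's theorem gives $\nu(x)=3\sigma+\frac32|x|^2+1$.
Hence $x$ receives
\begin{equation}\label{weight}
\frac{2\nu(x)-1}3-|x|^2 .
\end{equation}
This also holds for $x=0$ if we put $\nu(0)=1/2$.
Since $\sum_{x\in V}\nu(x)=n^2/2$, the first claim follows.

If $|x|=r$ and the circle has $k$ lattice points, then $\nu(x)=n-k/2$ and each open arc of the lens has $k/3-1$ lattice points.
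So $\deg_V(x)$ exceeds \eqref{weight} by $(k/3-1)+5/3$, which gives the second claim.
\end{proof}

\begin{example}
The disks with $7$, $19$, and $37$ points have second moments $6$, $48$, and $186$, and so contain $8$, $66$, and $258$ equilateral triangles.
\end{example}

For an arc $I$ of $\R/2\pi\Z$, let $V[I]$ be the number of $x\in V$ with $\arg x\in I$, where $\arg0=0$.
Put $I_\theta=[\theta-2\pi/3,\theta+2\pi/3)$.
If $V$ is a lattice disk centered at $0$, symmetry gives $V[I_\theta]=\frac23|V|+O(1)$.

\begin{lemma}\label{degree}
Let $1\le W\le R/10$, let $V$ be $(0,R,W)$-round, and let $x\in\Lambda$ satisfy $\big||x|-R\big|\le W$.
Then
\[
\deg_V(x)=V[I_{\arg x}]-|x|^2+O(W^2).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{pick} the formula holds for $V'=\Lambda(0,|x|)$.
The function $g=1_V-1_{V'}$ is supported in the annulus $\big||y|-R\big|\le W$, and
\[
\deg_V(x)-\deg_{V'}(x)=\sum_y g(y)\big(1_V(-\omega x-\omega^2y)+1_{V'}(-\omega^2x-\omega y)\big).
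\]
For $y$ in the annulus, let $\theta=\arg y-\arg x\in[-\pi,\pi)$.
The two points in the last factor have moduli $2R|\cos(\theta/2\pm\pi/3)|+O(W)$.
So, unless $\theta$ is within $O(W/R)$ of $0$ or $\pm2\pi/3$, that factor is $1$ for $|\theta|<2\pi/3$ and $0$ otherwise.
Only $O(W^2)$ lattice points of the annulus are exceptional, so the sum is $V[I_{\arg x}]-V'[I_{\arg x}]+O(W^2)$.
\end{proof}

\section{Lattice Points in Sectors}\label{sectors}

We use the classical estimate of Sierpi\'nski and van der Corput (see \cite{Kr}): uniformly in $c$ and $r\ge1$,
\begin{equation}\label{circle}
|\Lambda(c,r)|=\rho\pi r^2+O(r^{2/3}).
\end{equation}
We also need a local form of it.
Let $\psi(t)=t-\lfloor t\rfloor-1/2$ and $e(t)=e^{2\pi it}$, and let $m$ run over the integers of an interval of length at most $\ell$, where $\ell\ge1$.
The Erd\H os--Tur\'an inequality gives, for real $f$ and every positive integer $H$,
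\[
\sum_m\psi(f(m))\ll\frac\ell H+\sum_{j=1}^H\frac1j\Big|\sum_me(jf(m))\Big|.
\]
Van der Corput's bound states that $\sum_me(f(m))\ll\ell\lambda^{1/2}+\lambda^{-1/2}$ if $|f''|\asymp\lambda$.
The Kusmin--Landau bound states that $\sum_me(f(m))\ll1/\lambda$ if $f'$ is monotone and stays at distance at least $\lambda$ from $\Z$.
See \cite{GK,Mo} for these results.

Given a large $R$, let $H=\lceil R^{1/3}\rceil$.
Divide $\R/2\pi\Z$ into $6H$ equal half-open arcs, called {\it blocks}, starting from $-\pi/6$.

\begin{lemma}\label{disc}
Let $1\le W\le R/10$, and let $|c_k|\le1$ and $|r_k-R|\le W$ for $k=1,2$.
For an arc $I$, put
\[
\delta(I)=\Lambda(c_1,r_1)[I]-\Lambda(c_2,r_2)[I]-\rho R\int_I\big(r_1-r_2+\ip{c_1-c_2}{e^{i\theta}}\big)\,d\theta .
\]
Then $\delta(I)=O(R^{2/3}+W^2)$, and
\[
\sum_{\text{blocks }B}\ \sup_{\text{arcs }I\subseteq B}|\delta(I)|=O(R^{2/3}+HW^2).
\]
\end{lemma}

\begin{proof}
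By additivity and the sixfold symmetry of $\Lambda$, we need only consider arcs in $[-\pi/6,\pi/6)$.
Let $J(I)=\{\rho R\sin\theta:\theta\in I\}$, and let $f_k(t)$ be the largest real number with $t\omega+f_k(t)\in D(c_k,r_k)$.
For $|t|\le\rho R/2$ we have $-f_k''\asymp1/R$, $f_1-f_2=O(W)$, and $f_1'-f_2'=O(W/R)$.

The boundary of $D(c_k,r_k)$ has polar radius $r_k+\ip{c_k}{e^{i\theta}}+O(1/R)$.
So the quantity subtracted last in $\delta(I)$ is, up to $O(W^2)$, $\rho$ times the signed area between the circles in the sector over $I$.
Replace this sector by the half-strip $\{x:\operatorname{Re}x>0,\ \operatorname{Im}x\in R\sin I\}$.
This alters the region between the circles only within $O(W)$ of two points.
Counting along horizontal lattice lines now gives
\begin{align*}
\delta(I)&=\sum_{m\in J(I)}\big(\lfloor f_1(m)\rfloor-\lfloor f_2(m)\rfloor\big)-\int_{J(I)}(f_1-f_2)+O(W^2)\\
&=\sum_{m\in J(I)}\big(\psi(f_2(m))-\psi(f_1(m))\big)+O(W^2).
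\end{align*}
Both claims will therefore follow once we show, for $f=f_1$ and $f=f_2$, that
\begin{equation}\label{saw}
\sum_B\sup_{I\subseteq B}\Big|\sum_{m\in J(I)}\psi(f(m))\Big|\ll R^{2/3}.
\end{equation}

Each $J(B)$ has length $\asymp R/H$.
Fix $1\le j\le H$.
The intervals $jf'(J(B))$ are disjoint, have length $\asymp j/H$, and lie in an interval of length $O(j)$.
So for each integer $s\ge0$, only $O(j)$ of them have distance from $\Z$ in $[sj/H,(s+1)j/H)$.
For such a block, the sum of $e(jf(m))$ over any subinterval of $J(B)$ is $O(\sqrt{R/j})$ if $s=0$, by van der Corput's bound, and $O(H/(sj))$ if $s\ge1$, by the Kusmin--Landau bound.
The total over all blocks is $O(\sqrt{jR}+H\log H)$.
By the Erd\H os--Tur\'an inequality, the left side of \eqref{saw} is
\[
\ll\frac RH+\sum_{j=1}^H\frac{\sqrt{jR}+H\log H}j\ll R^{2/3}.\qedhere
\]
\end{proof}

\section{Triangles in Round Sets}\label{round}

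In this section $R=R_n$, and $V$ is a $(c,R,w)$-round $n$-set with $w=O(R^{-1/3})$.
By \eqref{circle}, $V$ differs from $\Lambda(c,R)$ in $O(R^{2/3})$ points.
Also by \eqref{circle}, for every $c$ the $n$ lattice points nearest to $c$ form such a set, however ties are broken.

\begin{lemma}\label{moment}
We have $\displaystyle\sum_{x\in V}|x-c|^2=\frac{\sqrt3}{4\pi}n^2-F(R,c)\,n^{3/4}+O(n^{2/3})$.
\end{lemma}

\begin{proof}
At the $O(R^{2/3})$ points where $V$ and $\Lambda(c,R)$ differ, $R^2-|x-c|^2=O(R^{2/3})$.
Hence
\[
\sum_{x\in V}|x-c|^2=nR^2-\sum_{x\in\Lambda}(R^2-|x-c|^2)_++O(R^{4/3}).
\]
The Fourier transform of $(R^2-|x|^2)_+$ is $\pi R^4/2$ at $0$.
At $\xi\in\Lambda^*\smallsetminus\{0\}$ it is
\[
\frac{R^2J_2(2\pi R|\xi|)}{\pi|\xi|^2}=\frac{R^{3/2}\cos(2\pi R|\xi|-5\pi/4)}{\pi^2|\xi|^{5/2}}+O(R^{1/2}|\xi|^{-7/2}),
\]
by the usual asymptotic formula for the Bessel function $J_2$.
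Poisson summation shows that the sum over $\Lambda$ is $nR^2/2+F(R,c)n^{3/4}+O(R^{1/2})$.
Finally, $nR^2/2=\sqrt3\,n^2/(4\pi)$.
\end{proof}

Let $h$ be the indicator function of $I_0$ on $\R/2\pi\Z$.
For $k\ne0$,
\begin{equation}\label{hhat}
\int h(\theta)e^{-ik\theta}\,d\theta=\frac{2\sin(2\pi k/3)}k .
\end{equation}
Thus $h(\theta)=\frac23+\frac{\sqrt3}\pi\cos\theta+h_0(\theta)$, where the Fourier coefficients of $h_0$ of orders $0$ and $\pm1$ vanish.

\begin{proposition}\label{count}
We have
\[
S(V)=\gamma n^2-\frac n3+F(R,c)\,n^{3/4}+O(n^{2/3}).
\]
\end{proposition}

\begin{proof}
Translate by a lattice vector so that $|c|\le1$.
For large $n$, the set $V_0=\Lambda(0,R-2)$ lies in $V$, and $Y=V\smallsetminus V_0$ has $O(R)$ points.
Add the points of $Y$ to $V_0$ one at a time.
All the intermediate sets are $(0,R,2)$-round, so Lemma \ref{degree} gives
\[
S(V)=S(V_0)+\sum_{x\in Y}\Big(\frac23|V_0|-|x|^2\Big)+\frac12\sum_{x,y\in Y}h(\arg x-\arg y)+O(R).
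\]
The error absorbs the $O(R)$ pairs whose arguments differ by $0$ or $\pm2\pi/3$.
Lemma \ref{pick} and the decomposition of $h$ turn this into
\begin{equation}\label{expand}
S(V)=\frac{n(n-1)}3-\sum_{x\in V}|x|^2+\frac{\sqrt3}{2\pi}\Big|\sum_{x\in Y}\frac x{|x|}\Big|^2+\frac Q2+O(R),
\end{equation}
where $Q=\sum_{x,y\in Y}h_0(\arg x-\arg y)$.

Let $v$ be the centroid of $V$.
The points of $V_0$ sum to zero, and $|x|=R+O(1)$ on $Y$, so
\begin{equation}\label{centroid}
\sum_{x\in Y}\frac x{|x|}=\frac{nv}R+O(1).
\end{equation}
Both sides are $O(R)$, and $n/R^2=2\pi/\sqrt3$.
Hence the third term of \eqref{expand} is $n|v|^2+O(R)$, and
\begin{equation}\label{SM}
S(V)=\frac{n(n-1)}3-M(V)+\frac Q2+O(R).
\end{equation}

Define a signed measure $\delta$ on $\R/2\pi\Z$ by
\[
\delta(I)=Y[I]-\rho R\int_I\big(2+\ip c{e^{i\theta}}\big)\,d\theta ,
\]
and let $m_B=\sup_{I\subseteq B}|\delta(I)|$ for each block $B$.
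Since $V$ differs from $\Lambda(c,R)$ in $O(R^{2/3})$ points, Lemma \ref{disc} gives $\sum_Bm_B=O(R^{2/3})$.
In particular $\delta(I)=O(R^{2/3})$ for all arcs, and integration by parts gives $\int e^{i\theta}d\delta=O(R^{2/3})$.
The left side of \eqref{centroid} is therefore $nc/R+O(R^{2/3})$.
So $v=c+O(R^{-1/3})$, and
\begin{equation}\label{Mc}
M(V)=\sum_{x\in V}|x-c|^2+O(R^{4/3}).
\end{equation}

It remains to bound $Q$.
Convolution with $h_0$ annihilates $2+\ip c{e^{i\theta}}$, so $Q=\int p\,d\delta$ with $p=h_0*\delta$.
Now $p(\theta)$ is $\delta((\theta-2\pi/3,\theta+2\pi/3])$ plus a trigonometric polynomial of degree one with coefficients $O(R^{2/3})$.
Thus $\sup|p|=O(R^{2/3})$, and the oscillation of $p$ on a block satisfies
\[
\osc_Bp\le m_{B+2\pi/3}+m_{B-2\pi/3}+O(R^{2/3}/H).
\]
The total variation of $\delta$ on a block is $O(R/H)=O(R^{2/3})$.
Comparing $p$ with one of its values on each block, we get
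\[
|Q|\le\sup|p|\sum_Bm_B+O(R^{2/3})\sum_B\osc_Bp=O(R^{4/3}).
\]
The proposition follows from \eqref{SM}, \eqref{Mc}, and Lemma \ref{moment}.
\end{proof}

\section{A Continuous Inequality}\label{continuous}

Put $\kappa=3\gamma=0.5865\ldots$.
For functions on $\R^2$, let
\[
\mathcal I(f_1,f_2,f_3)=\iint f_1(x)f_2(y)f_3(-x-y)\,dx\,dy .
\]
The Riesz--Sobolev inequality says that, among indicator functions of sets of three given areas, $\mathcal I$ is largest for disks centered at $0$.
Burchard \cite{Bu} determined the cases of equality.
For three equal positive areas they are, up to null sets, the triples $E+c_1,E+c_2,E+c_3$, where $E$ is a solid ellipse centered at $0$ and $c_1+c_2+c_3=0$.

\begin{lemma}\label{riesz}
Let $f_1,f_2,f_3\colon\R^2\to[0,1]$ have finite integrals $a_1,a_2,a_3$.
Then
\[
\mathcal I(f_1,f_2,f_3)\le\kappa(a_1a_2a_3)^{2/3}.
\]
If equality holds and $a_1a_2a_3>0$, then $f_i=1_{E+c_i}$ almost everywhere, with $E$ and the $c_i$ as above.
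\end{lemma}

\begin{proof}
First take centered disks of radii $r_1\le r_2\le r_3$, and call the value $\tau$.
The scale-invariant ratio $\tau/(a_1a_2a_3)^{2/3}$ is at most $(r_1r_2/r_3^2)^{2/3}$, because $\tau\le a_1a_2$.
So it is at most $4^{-2/3}<\kappa$ if $r_3\ge4r_1$ or $r_3\ge r_1+r_2$.

Otherwise the $r_i$ are the sides of a triangle, with opposite angles $\alpha_i$ and area $\Delta$.
Two disks of radii $r_2,r_3$ with centers $r_1$ apart meet in area $r_2^2\alpha_3+r_3^2\alpha_2-2\Delta$, so
\[
r_1\frac{\partial\tau}{\partial r_1}=2\pi r_1^2(r_2^2\alpha_3+r_3^2\alpha_2-2\Delta),
\]
and likewise for the other indices.
As $\tau$ is homogeneous of degree four, Euler's identity gives $\tau(1,1,1)=\kappa\pi^2$.
So the ratio attains its maximum at a nondegenerate triangle, where the three numbers $r_i\,\partial\tau/\partial r_i$ must agree.
From $r_2r_3=2\Delta/\sin\alpha_1$ and $r_1^2=2\Delta(\cot\alpha_2+\cot\alpha_3)$ we get
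\[
r_i\frac{\partial\tau}{\partial r_i}=\Sigma-8\pi\Delta^2\Big(\frac{\alpha_i}{\sin^2\alpha_i}-\cot\alpha_i\Big),
\]
with $\Sigma$ independent of $i$.
The function in parentheses has derivative $2(\sin\alpha-\alpha\cos\alpha)/\sin^3\alpha>0$ on $(0,\pi)$.
Hence the maximum is $\kappa$, attained only for equal radii.

For indicator functions the lemma now follows from the two theorems just quoted.
In general, write $f_i=\int_0^11_{\{f_i>t\}}\,dt$ and use Jensen's inequality:
\[
\mathcal I(f_1,f_2,f_3)\le\kappa\prod_{i=1}^3\int_0^1\area(\{f_i>t\})^{2/3}\,dt\le\kappa(a_1a_2a_3)^{2/3}.
\]
Equality with $a_1a_2a_3>0$ forces each $\area(\{f_i>t\})$ to be constant for almost all $t\in(0,1)$, and then each $f_i$ is an indicator function.
\end{proof}

\section{Nearly Optimal Sets}\label{nearly}

In this section and the next, we work with sequences of $n$-sets $V$ with $n\to\infty$, and suppress the index.
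The result of this section is the following.

\begin{proposition}\label{stability}
If $S(V)\ge(\gamma-o(1))n^2$, then after a similarity $V$ differs from some $\Lambda(c,R_n)$ in $o(n)$ points.
\end{proposition}

The proof needs two lemmas.
Let $\kappa^*=\limsup3S(n)/n^2$.
Then $\kappa\le\kappa^*\le1$ by Proposition \ref{count} and the trivial bound $T(V)\le n^2$.
Uniformly for $|X|\le n$, we have
\begin{equation}\label{subsets}
T(X)\le\kappa^*|X|^2+o(n^2).
\end{equation}

We use the following facts about finite subsets of an abelian group; see \cite{TV}.
The energy $\mathsf E(X,Y)=\sum_t|X\cap(Y+t)|^2$ satisfies $\mathsf E(X,Y)^2\le\mathsf E(X,X)\mathsf E(Y,Y)$, and $x+y+z=0$ has at most $(\mathsf E(X,Y)|Z|)^{1/2}$ solutions in $X\times Y\times Z$.
The Balog--Szemer\'edi--Gowers theorem says that if $\mathsf E(Y,Y)\gg|Y|^3$, then some $Y'\subseteq Y$ has $|Y'|\gg|Y|$ and $|Y'-Y'|\ll|Y|$.
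Ruzsa's triangle inequality is $|X-Z||Y|\le|X-Y||Y-Z|$.
The Pl\"unnecke--Ruzsa inequality shows that $|X-X|\ll|X|$ implies $|X+X+X+X|\ll|X|$.
For $X\subseteq\C$, write $\widetilde X=X\cup\omega X\cup\omega^2X$.

\begin{lemma}\label{doubling}
Suppose that $T(V)/n^2\to\kappa^*$.
After deleting $o(n)$ points and passing to a subsequence, $|\widetilde V+\widetilde V|=O(n)$.
\end{lemma}

\begin{proof}
Repeatedly delete a point whose degree in the current set is less than $n/10$.
If $\beta n$ points are deleted, then $T$ drops by at most $0.3\beta n^2$, and \eqref{subsets} gives $\kappa^*-0.3\beta\le\kappa^*(1-\beta)+o(1)$.
So $\beta=o(1)$, and we may assume that $\deg_V(x)\ge n/11$ on $V$.

Let $\epsilon=1/1000$.
If $Y\subseteq V$ and $|Y|\ge\epsilon n$, then \eqref{eq} has $\gg n^2$ solutions in $Y\times V\times V$.
So $\mathsf E(Y,\omega V)\gg n^3$, and hence $\mathsf E(Y,Y)\gg n^3$.
Repeated use of the Balog--Szemer\'edi--Gowers theorem gives disjoint sets $V_1,\ldots,V_m\subseteq V$ that cover all but $\epsilon n$ points, with $|V_j|\gg n$ and $|V_j-V_j|\ll n$.

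Pass to a subsequence on which $m$ is constant and, for any two of the sets $\omega^aV_j$, say $X$ and $Y$, the ratio $|X-Y|/n$ is bounded or tends to infinity.
Write $X\sim Y$ in the first case.
By the triangle inequality this is an equivalence relation, and multiplication by $\omega$ permutes its classes.
If $\mathsf E(X,Y)\gg n^3$ along a subsequence, then some $X'=X\cap(Y+t)$ has $\gg n$ points, and $|X-Y||X'|\le|X-X||Y-Y|$ shows that $X\sim Y$.
Therefore \eqref{eq} has $o(n^2)$ solutions in $V_i\times V_j\times V_k$ unless $V_i\sim\omega V_j\sim\omega^2V_k$.

Merge those $V_j$ whose classes lie in the same orbit under $\omega$.
Call the resulting sets $Z_l$, and let $Z$ be the largest.
By \eqref{subsets},
\[
T(V)\le3\epsilon n^2+\sum_lT(Z_l)+o(n^2)\le3\epsilon n^2+\kappa^*n|Z|+o(n^2).
\]
So for large $n$ we have $|Z|\ge(1-6\epsilon)n$, and $T(Z)\ge T(V)-18\epsilon n^2>n^2/2$.
If the orbit belonging to $Z$ had three classes, they would split $Z$ into sets $X_0,X_1,X_2$ with
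\[
T(Z)\le|X_0||X_1|+|X_1||X_2|+|X_2||X_0|+o(n^2)\le n^2/3+o(n^2).
\]
So the orbit is a single class, and $|\widetilde Z-\widetilde Z|=O(n)$.
Every $x\in V$ has degree greater than $2|V\smallsetminus Z|$, so $x=-\omega y-\omega^2z$ for some $y,z\in Z$.
Thus $\widetilde V\subseteq-(\widetilde Z+\widetilde Z)$, and the Pl\"unnecke--Ruzsa inequality finishes the proof.
\end{proof}

\begin{lemma}\label{limit}
Fix $d\ge2$, and let $N_1,\ldots,N_d$ be positive integers depending on $n$, with $N_1,N_2\to\infty$ and $N_1\cdots N_d=O(n)$.
Let $A_1,A_2,A_3$ be $n$-subsets of $\Z^d\cap\prod_j[-N_j,N_j]$.
Suppose that $(\beta+o(1))n^2$ triples in $A_1\times A_2\times A_3$ have sum zero, where $\beta\ge\kappa$ is constant.
Then $\beta=\kappa$, and along a subsequence each $A_i$ differs in $o(n)$ points from a set
\[
A_i'=\Big\{z\in v_i+(L_0\times\{0\}):\Big(\frac{z_1}{10N_1},\frac{z_2}{10N_2}\Big)\in E+c_i\Big\}.
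\]
Here $v_i\in\Z^d$ may depend on $n$, but the finite-index subgroup $L_0\subseteq\Z^2$, the ellipse $E$, and the vectors $c_i$ do not.
\end{lemma}

\begin{proof}
We pass to subsequences freely.

{\it Step 1: a limit group.}
Reduce the $A_i$ into $G=\prod_j\Z/10N_j\Z$, which creates no new triples with sum zero.
We may assume that $n/|G|\to\alpha>0$.
Regard characters as homomorphisms to $\T=\R/\Z$, and normalize Fourier coefficients by the uniform probability measure.
List the characters of $G$ as $\chi_1,\chi_2,\ldots$, starting with $\chi_j(z)=z_j/(10N_j)$ for $j\le d$ and continuing in decreasing order of $\max_i|\widehat{1_{A_i}}(\chi)|$.
By Parseval's identity,
\begin{equation}\label{tail}
|\widehat{1_{A_i}}(\chi_j)|^2\le3/(j-d)\qquad(d<j\le|G|).
\end{equation}
Let $\Psi=(\chi_1,\chi_2,\ldots)\colon G\to\T^\N$, padded with zeros, and write $t_j$ for the coordinates on $\T^\N$.

By a diagonal argument, each finite integer relation $\sum m_j\chi_j=0$ either holds for all large $n$ or fails for all large $n$.
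The relations that hold define a closed subgroup $X\subseteq\T^\N$, on which the $t_j$ satisfy these relations and no others.
Comparing Fourier coefficients shows that the image under $\Psi$ of the uniform measure converges weakly to the Haar measure $\mu$ of $X$.
We may assume that the image of its restriction to $A_i$ converges weakly as well.
The limit is $f_i\mu$, with $0\le f_i\le1$ and $\int f_i\,d\mu=\alpha$, and it is supported where $t_1,\ldots,t_d\in[-\frac1{10},\frac1{10}]$.

The $t_j$ are distinct characters of $X$, and $\widehat{f_i}(t_j)=\lim\widehat{1_{A_i}}(\chi_j)$.
Any other character of $X$ has the form $\sum m_jt_j$, where the position of $\sum m_j\chi_j$ in the list tends to infinity.
So $\widehat{f_i}$ vanishes there, by \eqref{tail}.
Dominated convergence, again using \eqref{tail}, gives
\begin{equation}\label{trilinear}
\iint f_1(x)f_2(y)f_3(-x-y)\,d\mu(x)\,d\mu(y)=\sum_j\prod_{i=1}^3\widehat{f_i}(t_j)=\beta\alpha^2.
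\end{equation}

Since $N_1,N_2\to\infty$, there is no relation between $t_1$ and $t_2$, so $(t_1,t_2)\colon X\to\T^2$ is onto.
Let $K$ be its kernel, with Haar probability measure.
As $\R^2$ is divisible, there is a homomorphism $\lambda\colon\widehat X\to\R^2$ taking $t_1,t_2$ to the standard basis.
Define a continuous homomorphism $\sigma\colon\R^2\to X$ by $\eta(\sigma(x))=\lambda(\eta)\cdot x\bmod1$ for $\eta\in\widehat X$.
Then $(x,k)\mapsto\sigma(x)+k$ is a measure-preserving bijection from $[-\frac12,\frac12)^2\times K$ to $X$.
We thus regard each $f_i$ as a function on $\R^2\times K$ supported in $[-\frac1{10},\frac1{10}]^2\times K$.
The supports are small enough that this does not change the integral in \eqref{trilinear}.

{\it Step 2: the limit functions.}
Let $a_i(k)=\int f_i(x,k)\,dx$, which has mean $\alpha$.
Choose $(k_1,k_2,k_3)\in K^3$ uniformly subject to having sum zero, so that the $k_i$ are pairwise independent.
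Writing $a_i$ for $a_i(k_i)$, we get from Lemma \ref{riesz} and the inequality of arithmetic and geometric means that
\[
\beta\alpha^2\le\kappa\,\mathbb E\big[(a_1a_2a_3)^{2/3}\big]\le\frac\kappa3\,\mathbb E[a_1a_2+a_2a_3+a_3a_1]=\kappa\alpha^2 .
\]
Hence $\beta=\kappa$, and almost surely both inequalities are equalities.

Let $K_i=\{k:a_i(k)>0\}$.
Almost surely $a_1a_2=a_2a_3=a_3a_1$, so any two of the events $k_i\in K_i$ imply the third.
It follows that the $K_i$ have the same positive measure, and that $K_1=-k-K_2$ up to a null set for almost every $k\in K_3$.
Let $K_0$ be the closed subgroup of translations that preserve $K_1$ up to null sets.
Then almost all of $K_3$ lies in one coset of $K_0$, so $K_0$ is open, of finite index $q$.
Up to null sets, $K_1$ is a union of cosets of $K_0$.
Comparing measures, we see that each $K_i$ is a single coset $k_i^*+K_0$ up to a null set.

Condition on $k_i\in K_i$ for all $i$; the $k_i$ remain pairwise independent.
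By Lemma \ref{riesz}, almost surely $f_i(\cdot,k_i)=1_{E+c_i(k_i)}$, with $\sum_ic_i(k_i)=0$.
The centered ellipse $E$ is determined by $k_1$ and also by $k_2$, so it is constant.
The vectors $c_i(k_i)$ are bounded and pairwise independent, so their variances sum to zero and they too are constant.
Thus $f_i$ is the indicator function of $(E+c_i)\times(k_i^*+K_0)$.

{\it Step 3: return to the finite sets.}
For $3\le j\le d$, the support condition puts the subgroup $t_j(K_0)$ inside $[-\frac15,\frac15]$, so it is trivial.
We can therefore choose a finite set $\mathcal H$ of characters of $X$, containing $t_3,\ldots,t_d$, whose restrictions to $K$ are exactly the characters trivial on $K_0$.
Write each $\eta\in\mathcal H$ as an integer combination of coordinates, so that it is defined on $\T^\N$.
As $q\eta$ vanishes on $K$, a relation $q\eta=m_1t_1+m_2t_2$ holds on $X$, and hence on $\Psi(G)$ for large $n$.
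For $t\in\T^\N$, let $x(t)\in[-\frac12,\frac12)^2$ represent $(t_1,t_2)$, and put
\[
\eta'(t)=\eta(t)-(m_1,m_2)\cdot x(t)/q\in\T.
\]
Then $\eta'(\sigma(x)+k)=\eta(k)$.
On the fundamental box $\Z^d\cap\prod_j[-5N_j,5N_j)$ of $G$, the function $\eta'\circ\Psi$ is the restriction of a homomorphism $\Z^d\to\frac1q\Z/\Z$.
There are finitely many such homomorphisms, so we may take this one to be independent of $n$.
For $\eta=t_j$ with $3\le j\le d$, the relation forces $m_1=m_2=0$, and so $\eta'\circ\Psi=\chi_j$.

Let $Y_i$ be the set of $t\in\T^\N$ such that $x(t)\in E+c_i$ and $\eta'(t)$ is within $1/(3q)$ of $\eta(k_i^*)$ for every $\eta\in\mathcal H$.
Its boundary is $\mu$-null, and $1_{Y_i}=f_i$ almost everywhere on $X$.
Let $A_i'$ be the preimage of $Y_i$ in the fundamental box.
By weak convergence, both $|A_i'|/|G|$ and $|A_i\cap A_i'|/|G|$ tend to $\alpha$, so $A_i$ and $A_i'$ differ in $o(n)$ points.
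The conditions coming from $\mathcal H$ fix $z_3,\ldots,z_d$, and confine $(z_1,z_2)$ to a coset of a subgroup $L_0\supseteq q\Z^2$ that is independent of $i$ and $n$.
So $A_i'$ has the stated form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stability}]
It suffices to show that $\kappa^*=\kappa$, and that every sequence with $T(V)/n^2\to\kappa^*$ has a subsequence satisfying the conclusion.
Take such a sequence and apply Lemma \ref{doubling}.

By Freiman's theorem \cite{GR}, a set with $O(n)$ points and bounded doubling in a torsion-free group lies in a progression of bounded rank and size $O(n)$.
Adding the base point as a generator makes the progression symmetric, and by \cite{TV2} it can be enlarged to a $3$-proper one of bounded rank and size $O(n)$.
Explicitly,
\[
\widetilde V\subseteq\{z_1g_1+\cdots+z_dg_d:z\in\Z^d,\ |z_j|\le N_j\},
\]
where $d=O(1)$, $N_1\ge\cdots\ge N_d\ge1$, $N_1\cdots N_d=O(n)$, and the sums with $|z_j|\le3N_j$ are distinct.
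We may take $d$ constant.
If $d=1$, or if $N_2$ were bounded along a subsequence, then both $V$ and $\omega V$ would be covered by $O(1)$ lines parallel to $g_1$, forcing $n=O(1)$.
So $d\ge2$ and $N_2\to\infty$.
Lemma \ref{limit} applies to the sets of coordinate vectors of $V$, $\omega V$, and $\omega^2V$, and gives $\kappa^*=\kappa$.

For large $n$, the numbers $g_1,g_2$ are independent over $\R$.
Otherwise all but $o(n)$ points of $V$ would be collinear, and $T(V)=o(n^2)$.
So $L=\{z_1g_1+z_2g_2:(z_1,z_2)\in L_0\}$ is a lattice.
Up to $o(n)$ points, $V=\Gamma_1\cap E_1$ and $\omega V=\Gamma_2\cap E_2$, where the $\Gamma_i$ are cosets of $L$ and the $E_i$ are translates of one ellipse.
A fixed basis of $L_0$ gives a basis $u_1,u_2$ of $L$, and an affine map taking $E_i$ to the unit disk shrinks $u_1,u_2$ to length $o(1)$.
Hence, uniformly for convex $\Omega\subseteq E_i$,
\begin{equation}\label{convex}
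|\Gamma_i\cap\Omega|=n\area(\Omega)/\area(E_i)+o(n).
\end{equation}

In particular $|V\cap(V+u_j)|=n-o(n)$, so two points of $\omega V\cap\Gamma_2$ differ by $\omega u_j$.
Thus $\omega L\subseteq L$.
Since $\Z[\omega]$ is a principal ideal domain, $L$ is a complex multiple of $\Lambda$.

Next, \eqref{convex} with $\Omega=E_2\cap\omega E_1$ shows that $E_2$ shares a proportion $1-o(1)$ of its area with a translate of its rotation through $2\pi/3$.
The shared area is at most a constant times the square of the minor axis, so the ratio of the axes is bounded.
After translating and rescaling, every limit of these ellipses has threefold symmetry and is a disk.
So the ratio of the axes tends to $1$.
Applying \eqref{convex} to the disk inscribed in $E_1$, and taking a similarity from $\Gamma_1$ to $\Lambda$, gives the conclusion.
\end{proof}

\section{Optimal Sets}\label{optimal}

Let $V$ be optimal, and let $t=\min_{x\in V}\deg_V(x)$.
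A point $x\in V$ lies in $\deg_V(x)-1$ triangles, and a point $y\notin V$ forms at least $\deg_V(y)-2$ triangles with $V\smallsetminus\{x\}$.
Exchanging them cannot increase $S$, so
\begin{equation}\label{threshold}
\deg_V\ge t\ \text{ on }V,\qquad\deg_V\le t+1\ \text{ on }\C\smallsetminus V.
\end{equation}

\begin{proposition}\label{rigid}
For large $n$, every optimal $n$-set is similar to a $(c,R,w)$-round subset of $\Lambda$ with $R=R_n$ and $w=O(R^{-1/3})$.
\end{proposition}

\begin{proof}
It suffices to prove this for an arbitrary sequence of optimal sets.
By Propositions \ref{count} and \ref{stability}, we may assume that $V$ differs from $\Lambda(c,R)$ in $o(n)$ points.
Let $\ell(s)$ be the area common to two unit disks with centers $s$ apart.
Uniformly in $x$,
\[
\deg_V(x)=\begin{cases}\rho R^2\ell(|x-c|/R)+o(n)&\text{if }x\in\Lambda,\\ o(n)&\text{if }x\notin\Lambda,\end{cases}
\]
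where the second case holds because no solution of \eqref{eq} has exactly two entries in $\Lambda$.
The set $V$ contains a lattice point with $|x-c|\ge R-o(R)$ and omits one with $|x-c|\le R+o(R)$.
So \eqref{threshold} gives $t=\rho R^2\ell(1)+o(n)$.
The function $\ell$ is strictly decreasing on $[0,2]$ and zero afterwards.
Using \eqref{threshold} again, we find that $V\subseteq\Lambda$ and that $V$ is $(c,R,o(R))$-round.

Now choose $c$ and $w\ge0$ so that $V$ is $(c,R,w)$-round with $w$ as small as possible.
Then $w=o(R)$, and after a lattice translation $|c|\le1$.
Suppose, for a contradiction, that $wR^{1/3}\to\infty$ along a subsequence.
We apply Lemmas \ref{degree} and \ref{disc} with $W=3w+2$, for which $R^{2/3}+W^2=o(Rw)$.

Put $s(x)=(|x-c|-R)/w$.
Lemma \ref{disc} for two disks centered at $c$ gives, uniformly for arcs $I$ and $-3\le a<b\le3$,
\begin{equation}\label{equi}
|\{x\in\Lambda:\arg x\in I,\ a<s(x)\le b\}|=\rho Rw\,(b-a)|I|+o(Rw).
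\end{equation}
Let $G(I)=V[I]-\Lambda(c,R)[I]$.
The two sets differ only where $|s|\le1$, so $|G(I)|\le Rw\,(O(|I|)+o(1))$.
Lemma \ref{disc} for $D(c,R)$ and $D(0,R)$ gives
\[
\Lambda(c,R)[I_\theta]=\tfrac23|\Lambda(0,R)|+2R\ip c{e^{i\theta}}+o(Rw).
\]
If $x\in\Lambda$, $|s(x)|\le3$, and $\theta=\arg x$, then
\[
2R\ip c{e^{i\theta}}-|x|^2=-|x-c|^2+O(W)=-R^2-2Rw\,s(x)+o(Rw).
\]
For such $x$, Lemma \ref{degree} therefore gives
\[
\deg_V(x)-t=2Rw\big(u(\theta)-s(x)+o(1)\big),\qquad u(\theta)=\frac{G(I_\theta)}{2Rw}+b_n,
\]
where $b_n$ does not depend on $x$.
By \eqref{threshold}, uniformly for these $x$,
\begin{equation}\label{graph}
s(x)\le u(\arg x)+o(1)\ \text{ if }x\in V,\qquad s(x)\ge u(\arg x)-o(1)\ \text{ if }x\notin V.
\end{equation}

The bound on $G$ shows that $|u(\theta)-u(\theta')|\le O(|\theta-\theta'|)+o(1)$.
By \eqref{equi} there are lattice points with $s\in(-3,-2]$, which lie in $V$, and with $s\in(2,3]$, which do not.
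So \eqref{graph} shows that $u$ is bounded.
By the Arzel\`a--Ascoli argument, along a further subsequence $u$ converges uniformly to a continuous function $U$.
From \eqref{equi}, \eqref{graph}, and roundness, we get $|U|\le1$ and
\[
\frac{G(I)}{Rw}\to\rho\int_IU\qquad\text{for every arc }I.
\]
Taking $I$ to be the whole circle and using \eqref{circle} gives $\int U=0$.
Taking $I=I_\theta$ gives
\[
U(\theta)=\frac1{\sqrt3}\int_{I_\theta}U+\text{constant}.
\]
By \eqref{hhat}, the integral operator on the right multiplies the $k$th Fourier coefficient by $2\sin(2\pi k/3)/(\sqrt3\,k)$, which has modulus at most $1/2$ when $|k|\ge2$.
Hence $U(\theta)=\ip\zeta{e^{i\theta}}$ for some $\zeta\in\C$ with $|\zeta|\le1$.

Move the center to $c'=c+w\zeta$.
Points with $|s(x)|>3$ stay on the same side of the circle.
For the others,
\[
|x-c'|-R=w\big(s(x)-U(\arg x)+o(1)\big).
\]
By \eqref{graph}, $V$ is $(c',R,o(w))$-round, contrary to the choice of $w$.
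\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{structure}]
Apply Proposition \ref{count} to the $n$ lattice points nearest to a maximizer of $F(R_n,\cdot)$.
This gives
\[
S(n)\ge\gamma n^2-n/3+\Phi_nn^{3/4}-O(n^{2/3}).
\]
By Proposition \ref{rigid}, we may also apply it to any optimal set, and with the center $c$ of that set we get
\[
S(n)=\gamma n^2-n/3+F(R_n,c)n^{3/4}+O(n^{2/3}).
\]
Since $F(R_n,c)\le\Phi_n$, this proves Theorem \ref{structure} and the first formula of Theorem \ref{main}.

Next, $M(n)$ is the minimum over $c$ of the sum of $|x-c|^2$ over the $n$ lattice points nearest to $c$.
Lemma \ref{moment} gives $M(n)=\frac{\sqrt3}{4\pi}n^2-\Phi_nn^{3/4}+O(n^{2/3})$, and the second formula follows.

It remains to examine $\Phi_n$.
Let $C_0=\rho^{1/4}\pi^{-11/4}$ and $Z=C_0\sum_{\xi\ne0}|\xi|^{-5/2}$, so that $\Phi_n\le Z$.
The function $\Phi_n-F(R_n,\cdot)$ on $\C/\Lambda$ is nonnegative with mean $\Phi_n$, so its Fourier coefficients have modulus at most $\Phi_n$.
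That is,
\[
\Phi_n\ge C_0|\xi|^{-5/2}\,|\cos(2\pi R_n|\xi|-5\pi/4)|\qquad(\xi\in\Lambda^*\smallsetminus\{0\}).
\]
Use this for a fixed $\xi$ and for $2\xi$.
The periodic functions $\cos(\theta-5\pi/4)$ and $\cos(2\theta-5\pi/4)$ have no common zero, so $\inf\Phi_n>0$.

Finally, write $|\xi|=\rho m\sqrt k$ with $m$ a positive integer and $k$ squarefree.
Since $2$ is prime in $\Z[\omega]$, the integer $m$ is even exactly when $\xi\in2\Lambda^*$.
The square roots of the squarefree integers are linearly independent over the rationals, and $R_{n+1}-R_n\to0$.
By Kronecker's theorem, there is a sequence of $n$ along which $\rho R_n\sqrt k\to1/2\pmod1$ for every squarefree $k$, and another along which all these limits are $0$.
Along the first,
\[
\Phi_n\ge F(R_n,0)\to(1-2^{-3/2})\,Z/\sqrt2 .
\]
Along the second, uniformly in $c$,
\[
F(R_n,c)\to-\frac{C_0}{\sqrt2}\sum_{\xi\ne0}\frac{\cos(2\pi\ip\xi c)}{|\xi|^{5/2}}\le\frac{Z}{2\sqrt2}.
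\]
The last inequality holds because the cosines belonging to $\xi,\omega\xi,\omega^2\xi$ have arguments with sum zero, and so add up to at least $-3/2$.
As $1-2^{-3/2}>1/2$, we conclude that $\liminf\Phi_n<\limsup\Phi_n$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AF} B.~M. \'Abrego and S.~Fern\'andez-Merchant, On the maximum number of equilateral triangles, I, {\it Discrete Comput. Geom.} 23 (2000), 129--135.
\bibitem{AFKK} B.~M. \'Abrego, S.~Fern\'andez-Merchant, D.~J. Katz, and L.~Kolesnikov, On the number of similar instances of a pattern in a finite set, arXiv:1501.00076.
\bibitem{BMP} P.~Brass, W.~Moser, and J.~Pach, {\it Research Problems in Discrete Geometry}, Springer, 2005.
\bibitem{Bu} A.~Burchard, Cases of equality in the Riesz rearrangement inequality, {\it Ann. of Math.} 143 (1996), 499--527.
\bibitem{Ch} M.~Christ, A sharpened Riesz--Sobolev inequality, arXiv:1706.02007.
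\bibitem{EP} P.~Erd\H os and G.~Purdy, Some extremal problems in geometry III, {\it Congr. Numer.} 14 (1975), 291--308.
\bibitem{GSl} R.~L. Graham and N.~J.~A. Sloane, Penny-packing and two-dimensional codes, {\it Discrete Comput. Geom.} 5 (1990), 1--12.
\bibitem{GK} S.~W. Graham and G.~Kolesnik, {\it Van der Corput's Method of Exponential Sums}, Cambridge University Press, 1991.
\bibitem{GR} B.~Green and I.~Z. Ruzsa, Freiman's theorem in an arbitrary abelian group, {\it J. Lond. Math. Soc.} 75 (2007), 163--175.
\bibitem{GS} B.~Green and O.~Sisask, On the maximal number of 3-term arithmetic progressions in subsets of $\Z/p\Z$, {\it Bull. Lond. Math. Soc.} 40 (2008), 945--955.
\bibitem{KP} D.~Krachun and F.~Petrov, On the size of $A+\lambda A$ for algebraic $\lambda$, arXiv:2010.00119.
\bibitem{Kr} E.~Kr\"atzel, {\it Lattice Points}, Kluwer, 1988.
\bibitem{Mo} H.~L. Montgomery, {\it Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis}, American Mathematical Society, 1994.
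\bibitem{RSXZZ} \v Z.~Ran{\dj}elovi\'c, X.~Shao, M.~W. Xu, S.~Zhang, and Y.~Zhou, Maximising the number of solutions to linear equations, arXiv:2609.06975.
\bibitem{Sz} B.~Szegedy, Limits of functions on groups, arXiv:1502.07861.
\bibitem{TV} T.~Tao and V.~Vu, {\it Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{TV2} T.~Tao and V.~Vu, John-type theorems for generalized arithmetic progressions and iterated sumsets, {\it Adv. Math.} 219 (2008), 428--449.
\end{thebibliography}

\end{document}
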